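\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{result}{Result}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{algorithm}{Algorithm}

\newcommand{\Ot}{\widetilde O}
\newcommand{\Ex}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\one}{\mathbf 1}
\newcommand{\tx}{\tilde x}
\newcommand{\Err}{\mathrm{Err}}

\title{Breaking the Square-Root Barrier for Minimum-Cost Flow\\ in Adaptive Graph Sketching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Adaptive graph sketching reads a graph through rounds of linear measurements, and is the standard way to process streams with edge deletions. Assadi, Kol, and Zhang determined how many rounds of $\Ot(n)$ measurements are needed for an exact minimum spanning tree. Much less is known for exact flows. With $\Ot(n)$ bits per round, the best known bound, even for two-party protocols, is the $\Ot(\sqrt n)$ iteration count of interior point methods.

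We show that $\sqrt n$ is not the right answer:
\begin{quote}
\emph{Exact minimum-cost flow can be computed from $\Ot(n^{1/3})$ rounds of $\Ot(n)$ linear measurements.}
\end{quote}
This holds for directed graphs with polynomially bounded costs and capacities. More generally, $\Ot(p)$ rounds of $\lceil n^2/p^3\rceil$ measurements suffice for every $p\le n^{1/3}$. It follows that minimum-cost flow takes $\Ot(n^{1/3})$ rounds in the Congested Clique, and that blackboard communication games cannot prove a larger pass lower bound for semi-streaming flow algorithms. Local computation is unrestricted.

The algorithm does not follow a central path. It averages posterior means of an optimal dual solution, and the minimax theorem then removes the prior.
\end{abstract}

\tableofcontents
\clearpage

\section{Introduction}

In \textbf{adaptive graph sketching}, an algorithm accesses an $n$-vertex graph only through linear measurements of its edge set. It proceeds in \emph{rounds}, and the measurements of a round may depend on all earlier answers. The usual budget is $\Ot(n)$ measurements per round. One such round can be carried out by one pass over a stream of edge insertions and deletions. It can also be carried out by one $\Ot(n)$-bit message from each of several parties who share the edges.

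Ahn, Guha, and McGregor~\cite{AGM} introduced this technique. They showed that one round suffices for connectivity and approximate minimum spanning trees (MSTs), and that $O(\log n/\log\log n)$ rounds suffice for exact MSTs. Assadi, Kol, and Zhang~\cite{AKZ} proved the last bound optimal, even among all dynamic streaming algorithms. Exact optimization thus needs adaptivity, and for MSTs we know how much.

The same question is wide open for shortest paths, bipartite matching, maximum flow, and their common generalization, \emph{minimum-cost flow}. For polynomially bounded weights, the best lower bound is again $\Omega(\log n/\log\log n)$~\cite{GO}. Polynomial lower bounds are known for much larger capacities~\cite{ACK,AGLMM}.

The upper bounds for flows come from the interior point method of Lee and Sidford~\cite{LS} and its successors, which take $\Ot(\sqrt n)$ iterations. Forster and de Vos~\cite{FdV} obtained $\Ot(\sqrt n)$ rounds in the Broadcast Congested Clique. Van den Brand, Song, and Weng~\cite{BSW} obtained $\Ot(\sqrt n)$ passes over an insertion-only stream, keeping $\Ot(n)$ new bits from each pass. This also gives a two-party protocol with $\Ot(\sqrt n)$ rounds of $\Ot(n)$ bits. Hoppenworth, Li, Mahabadi, and Tarnawski~\cite{HLMT} recently reached $n^{1/3+o(1)}$ semi-streaming passes for reachability and shortest paths, but their bound for bipartite matching is $n^{2/3+o(1)}$.

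We show that the iteration count of interior point methods is not the limit:
\begin{quote}
\emph{$\Ot(n^{1/3})$ rounds of graph sketching suffice for minimum-cost flow with general capacities.}
\end{quote}

\subsection{Our Contributions}

Throughout, costs, capacities and supplies are integers of absolute value at most $W$, and $\Ot(\cdot)$ hides factors polylogarithmic in $nW$.

\begin{result}\label{res:main}
For every integer $1\le p\le n^{1/3}$, an exact minimum-cost flow in a directed graph can be found with high probability from $\Ot(p)$ rounds of $\lceil n^2/p^3\rceil$ linear measurements.
\end{result}

By standard reductions, the same holds for maximum flow, minimum $s$-$t$ cut, maximum-weight bipartite matching, and shortest paths with negative lengths. We know of no earlier protocol for exact capacitated flows with $n^{1/2-\Omega(1)}$ rounds of $\Ot(n)$ bits, linear or otherwise. Linearity carries the result over to other models.

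\begin{result}\label{res:models}
Exact minimum-cost flow can be solved in $\Ot(n^{1/3})$ rounds of the Congested Clique. It can also be solved in $\Ot(n^{1/3})$ rounds by any number of parties who partition the arcs and each write $\Ot(n)$ bits per round on a blackboard.
\end{result}

Pass lower bounds, including that of~\cite{AKZ}, are usually proved through blackboard games. Result~\ref{res:models} shows that for flows with polynomial weights, this method cannot give more than $\Ot(n^{1/3})$ passes.

Our result has two limitations. First, it bounds measurements and rounds, and its local computation is not efficient. Second, it is not a semi-streaming algorithm, because it keeps the answers of all rounds. On a dynamic stream it takes $\Ot(n^{1/3})$ passes and $\Ot(n^{4/3})$ space. The polynomial-time algorithm of~\cite{BSW} takes $\Ot(n^{1/2})$ passes and $\Ot(n^{3/2})$ space.

\paragraph{Our techniques.}
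We first design the algorithm for a known input distribution. This use of the minimax theorem is familiar from online learning~\cite{BDKP}, and martingales of posterior expectations also drive the agreement protocols of~\cite{Aar}. There are three further ingredients.
\begin{description}
\item[Averaging posterior means.] We average successive posterior means of an optimal vector of vertex potentials. Reweighting in the style of Clarkson~\cite{Cla} (see~\cite{Ass} for its use in graph streams) ensures that each arc is overlooked only a few times. The slack that the arc collects at other times pays for these occasions.
\item[Making large deviations expensive.] Averaging alone gives $\sqrt n$ rounds. To go further, we use that one vertex with a large deviation forces large deviations at many neighbors. The skeleton lemma of~\cite{HLMT} uses a related observation for graph search.
\item[Learning which arcs are saturated.] An optimal flow can saturate $\Omega(n^2)$ arcs, which is too many to read. We keep an implicit guess of this set and show that every unsuccessful attempt improves the guess.
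\end{description}

Section~\ref{sec:overview} explains these ideas informally. Section~\ref{sec:prior} gives the algorithm for a known distribution, and Section~\ref{sec:worst} derives Results~\ref{res:main} and~\ref{res:models}.

\section{Preliminaries}

\paragraph{Notation.}
We write $z^+=\max(z,0)$ and $z^-=\max(-z,0)$. By increasing $W$, we may assume that $nW$ exceeds any given constant. Let $Q$ be the least power of two that is at least $(nW)^{10}$, and let $\delta=Q^{-2}$. A \emph{scale} is a power of two in $[\delta,Q]$. Fix an integer $L=\Theta(\log nW)$ large enough that there are at most $L$ scales, $(3/4)^L\le Q^{-4}$, and Fact~\ref{fact:cover} holds.

Let $s=L^{c}$ for a sufficiently large integer constant $c$. We write $a\lesssim b$ if $a\le L^{O(1)}b$ with an exponent that does \emph{not} depend on $c$. A quantity that is $\lesssim 1/s$ can therefore be made smaller than any constant. Appendix~\ref{app:tools} collects the general tools that we use.

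\paragraph{Flows.}
A \emph{possible arc} is a tuple $e=(u,v,c_e,\kappa_e)$ with distinct $u,v\in[n]$, integer cost $|c_e|\le W$ and integer capacity $1\le\kappa_e\le W$. The input is a set $E$ of possible arcs, with at most one for each ordered pair $(u,v)$. The integer supplies $b_u$ sum to zero and are known to the algorithm. We seek $0\le f\le\kappa$ with net outflow $b_u$ at each $u$ that minimizes $\sum_e c_ef_e$. The dual objective is
\[
\Phi(x)=\sum_{e=(u,v,c_e,\kappa_e)\in E}\kappa_e\,(x_u-x_v-c_e)^+-b\cdot x .
\]
We use the standard duality facts for feasible inputs. The minimum cost equals $-\min\Phi$, and $\Phi$ has an integer minimizer in the box $[-nW,nW]^n$. A feasible $f$ and a vector $x$ are both optimal if and only if $f_e=\kappa_e$ whenever $x_u-x_v>c_e$ and $f_e=0$ whenever $x_u-x_v<c_e$. On the box, $|\Phi|\le Q$.

\paragraph{Sketching model.}
A \emph{measurement} assigns an $O(L)$-bit integer $w(e)$ to every possible arc and returns $\sum_{e\in E}w(e)$. Fix $1\le p\le n^{1/3}$. A round consists of $k=\lceil n^2/p^3\rceil\ge n$ measurements.

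We use three kinds of \emph{batches}: making $j$ measurements; \emph{listing} all $j$ arcs of $E$ that satisfy a given predicate; and \emph{drawing} $j$ independent arcs of $E$ in proportion to given nonnegative weights $w(e)$. Each batch takes $O(L(1+j/k))$ rounds. Indeed, order the possible arcs and measure the total weight. The arc at any prescribed or random position of the cumulative weight is then found by binary search, and these searches run in parallel.

\section{Technical Overview}\label{sec:overview}

This section is informal and ignores logarithmic factors.

\subsection{A Square-Root Bound by Averaging}

Suppose first that capacities are infinite. The optimal potentials $x^*$ then satisfy $x^*_u-x^*_v\le c_e$ for every arc. Let $x_t$ be the posterior mean of $x^*$ after $t$ steps. It satisfies the constraint of every arc seen so far, and it has the right objective value in expectation. It may violate unseen arcs, so we hope that an average of the $x_t$ does not.

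Call an arc \emph{near} if its slack at $x_t$ is negative or small compared with the posterior uncertainty of $x^*_u-x^*_v$. We double the sampling probability of near arcs at each step. This costs about $n$ samples per step, and an unseen arc is near only a few times. At all other times its slack is comparable to some scale $r$ that bounds its uncertainty. Over $p$ steps it collects slack $pr$, which pays for a few violations of size up to $pr$.

To count larger violations, take a sparse cover of the uncertainty metric. It expresses the change in every potential difference, divided by $r$, through two out of about $n$ martingales. We call these \emph{slots}. Each slot ever exceeds $p$ with probability at most $1/p$, in which case we say that it \emph{dies}. One therefore expects about $n/p$ harmful steps. We can discard them if $n/p\le p$, which gives $p=\sqrt n$.

\subsection{Going Below the Square Root}

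Suppose that the potential of $u$ rises by $3pr$, and that $u$ has $K$ outgoing arcs of slack at most $r$ to living slots. Since $x^*$ satisfies these arcs, their heads must rise too. After reading the arcs of $u$, we can charge this harmful step to $K$ deaths. The number of harmful steps falls to $n/(Kp)$. Vertices with fewer than $K$ such arcs are read in full, which takes $nK/k$ rounds. For $k=n$, the choice $p=K=n^{1/3}$ balances these costs.

A difficulty remains. A vertex may have many arcs, almost all of which lead to dead slots. Reading it costs $n/p$, so we can afford only $n/p$ such vertices. The death probability does not bound their number directly, since an unknown neighborhood can be correlated with future deaths. It does once $2K$ of the neighbors are known \emph{in advance}. A second, slower reweighting arranges this.

\subsection{Capacities}

With finite capacities, $x^*$ violates the constraints of saturated arcs. We guess which arcs are saturated and reverse them. This writes $\Phi$ as a known affine function plus a penalty for wrong guesses. Let $G$ be roughly the expected penalty at $x^*$. We cap the sampling probabilities so that $x^*$ violates only about $n$ samples.

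The average $\bar x$ has the same affine part as $x^*$ in expectation. Unless $\bar x$ is already good enough, its penalty must therefore be at least about $G$. We show that almost all of this penalty comes from arcs that $x^*$ violates by as much in expectation, even conditioned on their presence. Reversing those arcs reduces the expected penalty by a constant factor. This can happen only logarithmically many times.

\section{An Algorithm for a Known Distribution}\label{sec:prior}

Call $x\in\delta\mathbb Z^n\cap[-nW,nW]^n$ a \emph{witness} for an integer $\Lambda$ if $\Phi(x)<\Lambda+1$. One measurement tests whether a given point is a witness.

\begin{theorem}[Distributional version of Result~\ref{res:main}]\label{thm:prior}
Let $|\Lambda|\le Q$ be an integer. For every distribution on feasible inputs with $\min\Phi\le\Lambda$, there is an $\Ot(p)$-round algorithm that finds a witness for $\Lambda$ with probability at least $1/2$.
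\end{theorem}

\subsection{Proof of Theorem~\ref{thm:prior}}

For each input fix a minimizer $x^*$ of $\Phi$ in the box. The \emph{record} of the algorithm consists of the outcomes of its batches and its own random choices. It excludes the marks defined below and the internal steps of the binary searches. All decisions depend only on the record.

An \emph{orientation} declares each possible arc $e=(u,v,c_e,\kappa_e)$ to be forward or reversed. A forward arc has tail $u$, head $v$, and $D_e(x)=x_u-x_v-c_e$. A reversed arc has tail $v$, head $u$, and $D_e(x)=x_v-x_u+c_e$. At most two arcs of $E$ share both tail and head. Since $z^+=z+(-z)^+$,
\[
\Phi(x)=\ell(x)+\sum_{e\in E}\kappa_eD_e(x)^+
\]
for an affine function $\ell$, which we learn with $n+1$ measurements. The \emph{gap} is then
\[
G=\Ex\bigl[\Lambda+\tfrac12-\ell(x^*)\bigm|\text{record}\bigr].
\]
Because $\Phi(x^*)\le\Lambda$, we always have
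\begin{equation}\label{eq:gap}
\Lambda+\tfrac12-\ell(x^*)\ \ge\ \tfrac12+\sum_{e\in E}\kappa_eD_e(x^*)^+ .
\end{equation}

The algorithm runs in \emph{phases}. Each phase tests one candidate point and produces a new orientation. It \emph{fails} if it finds no witness.

\begin{lemma}[Progress of a phase]\label{lem:phase}
Conditioned on the record at its start, a phase takes $\Ot(p)$ rounds in expectation. Its initial gap $G$ and final gap $G'$ satisfy
\[
\Ex\bigl[\sqrt{G'}\cdot\one_{\mathrm{fail}}\bigr]\le\Bigl(1-\frac1{2000}\Bigr)\sqrt G .
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:prior}]
Start with all arcs forward, so that $G\le 3Q$. Every gap is at least $1/2$ by~\eqref{eq:gap}. By Lemma~\ref{lem:phase}, the first $i$ phases all fail with probability at most $\sqrt{6Q}\,(1-1/2000)^i$. This is at most $1/4$ for some $i=O(L)$. Stopping at four times the expected number of rounds loses at most another $1/4$.
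\end{proof}

The rest of this section proves Lemma~\ref{lem:phase}. All probabilities are conditioned on the record at the start of the phase, so $G$, $\ell$ and the orientation are fixed.

\subsection{Description of a Phase}

Set
\[
T=s^3p,\qquad K=\lceil n/p^2\rceil,\qquad \mu=\frac{G}{ns},\qquad M=ns^5 .
\]
The phase has steps $t=0,\dots,LT-1$, split into $L$ \emph{epochs} of length $T$. Steps of epoch $j\in[L]$ have weight $a_t=2^j$. Let $A=\sum_ta_t$, so that $\sum_j2^j=A/T$. Let $\cF_t$ be the record at \emph{time $t$}, that is, just before step $t$. Put $x_t=\Ex[x^*\mid\cF_t]$, and let $\tx_t$ be a nearest point of $\delta\mathbb Z^n$. Then $|D_e(x_t)-D_e(\tx_t)|\le\delta$.

\paragraph{Slots.}
At time $t$, consider the pseudometric
\[
\Delta_t(u,v)=\Ex\bigl[\,|(x^*-x_t)_u-(x^*-x_t)_v|\bigm|\cF_t\bigr].
\]
For each scale $\rho$, fix a cover of $\Delta_t$ as in Fact~\ref{fact:cover}. A \emph{slot of time $t$} is a triple $\alpha=(u,C,r)$, where $r$ is a scale, $C$ is a cluster from a cover of scale at most $r$, and $u\in C$. There are at most $nL^3$ slots. If $z$ is the center of $C$, define
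\[
\xi_\alpha=\frac{(x^*-x_t)_u-(x^*-x_t)_z}{r},\qquad\text{so that}\qquad \Ex\bigl[|\xi_\alpha|\bigm|\cF_t\bigr]\le1 .
\]

For a possible arc $e$, let $d_t(e)$ be the least scale whose cover has a cluster containing both ends of $e$. Let $C$ be the first such cluster. Let $r_t(e)$ be the least scale that is at least $|D_e(\tx_t)|+d_t(e)$. If $e$ has tail $u$ and head $v$, its \emph{tail slot} is $\alpha=(u,C,r_t(e))$ and its \emph{head slot} is $\alpha'=(v,C,r_t(e))$. Then
\begin{equation}\label{eq:slots}
|D_e(x_t)|\le r_t(e),\qquad D_e(x^*)=D_e(x_t)+r_t(e)\,(\xi_\alpha-\xi_{\alpha'}).
\end{equation}
The arc is \emph{near} at time $t$ if $D_e(\tx_t)\ge-d_t(e)/(8L)$, and \emph{far} otherwise.

\paragraph{Stars.}
A \emph{star} $\sigma$ of time $t$ is given by a slot $\alpha$, a side (tail or head), and a power of two $\kappa_\sigma\in[1,W]$. It consists of the arcs with capacity in $[\kappa_\sigma,2\kappa_\sigma)$ whose slot on that side is $\alpha$. Every arc lies in two stars, and there are $\lesssim n$ stars. We write $|\sigma|$ for the number of arcs of $E$ in $\sigma$, and $r_\sigma$ for the scale of $\alpha$. Each arc of $\sigma$ has an \emph{other slot}. Any slot is the other slot of at most two arcs of $\sigma\cap E$.

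Let $y_\sigma=\xi_\alpha$ on the tail side and $y_\sigma=-\xi_\alpha$ on the head side. Let
\[
V_\sigma=\sum_{e\in\sigma\cap E}\kappa_eD_e(x^*)^+ .
\]
An arc is \emph{known} once it has been listed or drawn in this phase. A star of time $t$ is \emph{full} if it contains at least $2K$ arcs known at time $t$. An arc is \emph{short} at time $t$ if one of its two stars is not full.

\paragraph{Sampling.}
Each possible arc $e$ has one \emph{slow item}, with cap $1$. It also has a \emph{fast item} $(e,r)$ for each scale $r$, with cap $\min(1,\kappa_er/\mu)$. Every item gets a fresh independent uniform \emph{mark} in $[0,1]$. It also has a \emph{rate}, which starts at $2^{-L}$ times its cap.

An item of an arc in $E$ is \emph{sampled} when its mark is at most its rate. We list the newly sampled items before time $0$ and whenever rates change. The record shows which items are sampled, but not their marks.

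Let $U_t$ be the set of arcs $e\in E$ that, at time $t$, are near, are unknown, and have the item $(e,r_t(e))$ at its cap. This cap must be less than $1$, as otherwise $e$ would be known. The \emph{mass} of $e\in U_t$ is $\kappa_er_t(e)$, which is $\mu$ times the rate of that item. Let $m_t$ be the total mass of $U_t$.

\paragraph{References.}
Each epoch $j\ge2$ has $L$ \emph{references}. These are independent uniform times of epoch $j-1$, chosen during the last step of that epoch. Let $\tau$ be a reference. The full stars of time $\tau$ are called \emph{guarded}. For a slot $\alpha$ of time $\tau$ and $t\ge\tau$, put
\[
H_t(\alpha)=\Ex\bigl[|\xi_\alpha|\bigm|\cF_t\bigr].
\]
The slot \emph{dies} at the first time $t$ with $H_t(\alpha)>p$, and is \emph{dead} from then on.

\begin{algorithm}[Step $t$ of a phase]\label{alg:step}\leavevmode
\begin{enumerate}
\item For each possible arc $e$ that is near, double the rate of $(e,r_t(e))$ unless it is at its cap.
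\item Double the rate of a slow item after every $\lfloor T/(8L)\rfloor$ times at which its arc is short, unless the rate is $1$. List all newly sampled items.
\item If $t$ is a surprise (defined below), list one star that causes it.
\item Suppose that no alarm has been raised and that $t+1$ lies in an epoch $j\ge2$. If some reference of epoch $j$ has more than $sn/p$ slots dead at time $t$, raise an \emph{alarm} at time $t+1$. Otherwise, for each guarded star $\sigma$ of these references, measure the number $Z_{t+1}(\sigma)$ of arcs in $\sigma\cap E$ whose other slot is not dead at time $t$. If $Z_{t+1}(\sigma)<K$, list $\sigma$ unless it was listed before.
\item Measure $m_t$. If $m_t>0$, choose $I$ uniformly from $\{0,\dots,M-1\}$ and draw $I$ independent arcs from $U_t$ in proportion to mass.
\end{enumerate}
\end{algorithm}

Time $t$ is a \emph{surprise} if the counts $Z_t$ were measured and some guarded star $\sigma$ of the current references, not yet listed, satisfies
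\begin{equation}\label{eq:surprise}
\Ex[y_\sigma\mid\cF_t]>3p+\frac{\Ex[V_\sigma\mid\cF_t]}{\kappa_\sigma r_\sigma Z_t(\sigma)} .
\end{equation}
Let $\beta_t=\Lambda+\frac12-\ell(x_t)$. We also raise an alarm at time $t$ if $\beta_t>10G$, or if there have been more than $T/8$ surprises. Time $t$ is \emph{good} if it is not a surprise and no alarm was raised at or before $t$. Whether $t$ is good is determined by $\cF_t$.

\paragraph{End of the phase.}
Let $A'=\sum_{t\text{ good}}a_t$. If $A'>0$, we round the average $\bar x=\sum_{t\text{ good}}a_tx_t/A'$ to $\delta\mathbb Z^n$ and test whether it is a witness. For a possible arc $e$, define
\[
g_t(e)=\Ex\bigl[D_e(x^*)\bigm|\cF_t,\ e\in E\bigr],
\]
with value $0$ if the condition has probability zero. We flip the orientation of every possible arc with $g_{LT}(e)>0$. The new affine part is $\ell'=\ell+\sum_{e\in E\text{ flipped}}\kappa_eD_e$.

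\subsection{Proof of Lemma~\ref{lem:phase}}

We state four lemmas, deduce Lemma~\ref{lem:phase}, and then prove them in turn. Define
\[
Y_t=\sum_{e\text{ known at time }t,\text{ or }e\in U_t}\kappa_eD_e(x_t)^+ .
\]

\begin{lemma}[Cost]\label{lem:cost}
A phase takes $\Ot(p)$ rounds in expectation, and $\Ex[m_t]\lesssim G$ for every $t$.
\end{lemma}

\begin{lemma}[Alarms]\label{lem:alarm}
An alarm is raised with probability at most $1/2$.
\end{lemma}

\begin{lemma}[Averaging]\label{lem:avg}
There is a random variable $\Err\ge0$ with $\Ex[\Err]\lesssim GA/s$ such that
\[
\sum_{e\in E}\kappa_e\Bigl(\sum_{t\text{ good}}a_tD_e(x_t)\Bigr)^{+}\le\sum_{t\text{ good}}a_tY_t+\Err .
\]
\end{lemma}

\begin{lemma}[Calibration]\label{lem:cal}
It holds that
\[
\Ex\sum_ta_t\sum_{e\in U_t}\kappa_e\bigl(D_e(x_t)^+-g_{t+1}(e)^+\bigr)^+\lesssim GA/s .
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:phase}]
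The round bound is in Lemma~\ref{lem:cost}. Let $q$ be the probability that the phase finds a witness.

Rounding $\bar x$ changes $\Phi$ by less than $1/2$. So if $A'>0$ and the phase fails, then $\Phi(\bar x)>\Lambda+\frac12$. In that case
\[
\sum_{t\text{ good}}a_t\beta_t=A'\bigl(\Lambda+\tfrac12-\ell(\bar x)\bigr)\le A'\sum_{e\in E}\kappa_eD_e(\bar x)^+ .
\]
The left side is zero if $A'=0$, and it never exceeds $10GA$. Lemma~\ref{lem:avg} therefore gives
\begin{equation}\label{eq:main}
\Ex\sum_{t\text{ good}}a_t(\beta_t-Y_t)\le\Ex[\Err]+10qGA .
\end{equation}

We next compare $Y_t$ with the gain from flipping. Summing over possible arcs, put
\[
\Gamma_t=\Ex\Bigl[\sum_{e\in E}\kappa_eg_t(e)^+\Bigm|\cF_t\Bigr]=\sum_e\kappa_e\,\Ex\bigl[D_e(x^*)\one_{e\in E}\bigm|\cF_t\bigr]^+ .
\]
By Jensen's inequality, $\Gamma_t$ is a nonnegative submartingale. Its last value is $\Gamma_{LT}=\Ex[\ell'(x^*)-\ell(x^*)\mid\cF_{LT}]$. In particular, $\Ex[G']\le G$.

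If $e$ is known at time $t$, then $g_{t+1}(e)=D_e(x_{t+1})$, and so $D_e(x_t)^+\le\Ex[g_{t+1}(e)^+\mid\cF_t]$. Lemma~\ref{lem:cal} handles the arcs of $U_t$. Since goodness of $t$ is determined by $\cF_t$, we get
\[
\Ex\sum_{t\text{ good}}a_tY_t\le\Ex\bigl[A'(\ell'(x^*)-\ell(x^*))\bigr]+L^{O(1)}GA/s .
\]
For the same reason, $\Ex\sum_{t\text{ good}}a_t\beta_t=\Ex[A'(\Lambda+\frac12-\ell(x^*))]$. Substituting both into~\eqref{eq:main}, for large enough $c$,
\[
\Ex[A'G']\le(10q+0.001)\,GA .
\]

If there is no alarm, every epoch has at least $7T/8$ good times, so $A'\ge A/2$. When $q\le0.001$, this gives $\Ex[G'\one_{\text{no alarm}}]\le0.022\,G$. By Cauchy--Schwarz, Lemma~\ref{lem:alarm}, and $\Ex[G']\le G$,
\[
\Ex\sqrt{G'}\le\sqrt{0.022\,G}+\sqrt{G/2}\le0.9\sqrt G .
\]
When $q>0.001$, Cauchy--Schwarz gives $\Ex[\sqrt{G'}\one_{\mathrm{fail}}]\le\sqrt{0.999\,G}\le(1-1/2000)\sqrt G$.
\end{proof}

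\subsection{The Cost of a Phase}

For a set $S$ of items, count only those whose arcs are in $E$. Let $\pi_t(S)$ be the sum of their rates at time $t$, and $N_t(S)$ the number sampled by then.

Every set $S$ used below is determined by at most two rounded vectors, the covers of one time, and a subset of its slots or stars. This data has $\lesssim n$ bits. Applying Lemma~\ref{lem:sampling} for each fixed $E$ gives
\begin{equation}\label{eq:sampling}
\Ex[\pi_t(S)]\lesssim\Ex[N_t(S)]+n ,
\end{equation}
even if $S$ depends on events after time $t$.

Put $h_e=D_e(x^*)^++\delta$. By~\eqref{eq:gap}, $\Ex\sum_{e\in E}\kappa_eh_e\le2G$. A fast item can be sampled only if its mark is at most $\kappa_er/\mu$, and marks are independent of the input. Hence
\begin{equation}\label{eq:budget}
\Ex\sum_{(e,r)\text{ ever sampled}}\frac{h_e}{r}\le\frac{2LG}{\mu}=2Lns .
\end{equation}

\begin{claim}\label{clm:near}
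If $e$ is near at time $t$, then $r_t(e)\le18L\cdot\Ex[h_e\mid\cF_t]$. If $e$ is far, then $D_e(x_t)\le\delta$ and $r_t(e)\le18L\,(D_e(x_t)^-+\delta)$.
\end{claim}

\begin{proof}
Write $d=d_t(e)$ and $\tilde D=D_e(\tx_t)$, so that $r_t(e)\le2(|\tilde D|+d)$. If $e$ is far, then $\tilde D<0$ and $d\le8L|\tilde D|$, and both statements follow.

Suppose that $e$ is near, and let $h=\Ex[h_e\mid\cF_t]$. We first show that $d\le8Lh$. This is clear if $d=\delta$. Otherwise no cluster of scale $d/2$ contains both ends of $e$, so their distance in $\Delta_t$ exceeds $d/(2L)$. The variable $D_e(x^*)-D_e(x_t)$ has conditional mean zero, so its positive part has conditional mean at least $d/(4L)$. Also $D_e(x_t)^-\le d/(8L)+\delta$. Thus $h\ge d/(8L)$.

Finally, $-h\le-d/(8L)\le\tilde D\le h$, and so $r_t(e)\le2(1+8L)h$.
\end{proof}

Let $S_t=\{(e,r_t(e)):e\text{ is near at time }t\}$. By Claim~\ref{clm:near}, $N_t(S_t)$ is at most $18L\sum\Ex[h_e\mid\cF_t]/r$, summed over the fast items sampled by time $t$. These items are determined by $\cF_t$. So~\eqref{eq:budget} and~\eqref{eq:sampling} give
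\begin{equation}\label{eq:near}
\Ex[N_t(S_t)]\lesssim ns,\qquad\Ex[\pi_t(S_t)]\lesssim ns .
\end{equation}

The references are independent of everything that precedes their choice. In martingale arguments we may therefore regard them as fixed in advance. By Fact~\ref{fact:ville}, each slot $\alpha$ of a reference $\tau$ satisfies
\begin{equation}\label{eq:death}
\Pr[\alpha\text{ ever dies}\mid\cF_\tau]\le1/p .
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:cost}]
We have $m_t\le\mu\,\pi_t(S_t)$, so $\Ex[m_t]\lesssim G$ by~\eqref{eq:near}.

A phase has $\Ot(p)$ batches. It suffices to bound their expected total size by $\Ot(np+n^2/p^2)$, which is $\Ot(pk)$. Direct measurements, draws, and stars listed at surprises contribute $\Ot(n)$ per step.

Doubling the rate $\pi$ of an unsampled item samples it with probability at most $2\pi$. So fast items contribute $\Ot(n)$ per step by~\eqref{eq:near}.

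At any time, the stars that are not full contain $\lesssim nK$ known arcs. By~\eqref{eq:sampling}, the slow items of short arcs have expected total rate $\lesssim nK$. Charge each doubling of a slow item to the $\lfloor T/(8L)\rfloor$ short times that caused it, during which its rate was constant. The expected number of sampled slow items is then $\lesssim LT\cdot nK/\lfloor T/(8L)\rfloor\lesssim n^2/p^2$. At most one item is sampled before time $0$ in expectation.

Finally, fix $2K$ arcs of a guarded star that were known at its reference time. If the star is listed in line~4, more than $K$ of them have a dead other slot. By~\eqref{eq:death} and Markov's inequality, this has probability at most $2/p$. Such a star has at most $K+2sn/p$ arcs. These stars contribute $\Ot((n/p)(K+n/p))=\Ot(n^2/p^2)$ in expectation.
\end{proof}

\subsection{Counting Surprises}

\begin{claim}\label{clm:surprise}
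The expected number of surprises is $\lesssim n/(Kp)\le p$.
\end{claim}

\begin{proof}
Fix one of the at most $L^2$ references, say $\tau$. Consider a surprise $t$ at which line~3 lists a star $\sigma$ of $\tau$. By~\eqref{eq:slots}, every $e\in\sigma$ with other slot $\alpha_e$ satisfies
\[
y_\sigma\le1+|\xi_{\alpha_e}|+D_e(x^*)^+/r_\sigma .
\]
Let $B$ be the set of arcs counted by $Z_t(\sigma)$. As $\sigma$ was not listed earlier, $|B|\ge K$. Averaging over $B$ gives
\[
y_\sigma\le1+\frac1{|B|}\sum_{e\in B}|\xi_{\alpha_e}|+\frac{V_\sigma}{\kappa_\sigma r_\sigma Z_t(\sigma)} .
\]
The set $B$ is determined by $\cF_{t+1}$, because step $t$ lists $\sigma$. Taking expectations and using~\eqref{eq:surprise},
\[
\Ex\Bigl[\frac1{|B|}\sum_{e\in B}H_{t+1}(\alpha_e)\Bigm|\cF_t\Bigr]\ge3p-1\ge2p .
\]
Slots that are alive at time $t+1$ contribute at most $p$ to this average. The remaining slots $\alpha_e$ die at time $t$ or $t+1$, and each occurs for at most two arcs. Therefore
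\[
\Ex\Bigl[\sum_{\alpha\text{ dies at time }t\text{ or }t+1}H_{t+1}(\alpha)\Bigm|\cF_t\Bigr]\ge\frac{Kp}{2}.
\]

Now sum over these surprises. A slot with death time $\theta$ contributes at most $H_\theta(\alpha)+H_{\theta+1}(\alpha)$ in total, where $H$ is kept constant after the phase. By optional stopping, this has expectation at most $2\,\Ex|\xi_\alpha|\le2$. The expected number of surprises due to $\tau$ is thus at most $4nL^3/(Kp)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:alarm}]
By Claim~\ref{clm:surprise}, there are more than $T/8$ surprises with probability $\lesssim1/s^3$. By~\eqref{eq:death}, some reference has more than $sn/p$ dead slots with probability $\lesssim1/s$. The sequence $\beta_t$ is a nonnegative martingale with mean $G$, so it exceeds $10G$ with probability at most $1/10$.
\end{proof}

\subsection{Averaging}

\begin{proof}[Proof of Lemma~\ref{lem:avg}]
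Fix $e\in E$. Call $t$ a \emph{miss} if, at time $t$, the arc $e$ is near and unknown and the item $(e,r_t(e))$ is below its cap. Each miss doubles one of at most $L$ rates, and each rate doubles at most $L$ times. So there are at most $L^2$ misses.

At any other time, $e$ is counted in $Y_t$ or is far. By Claim~\ref{clm:near},
\begin{equation}\label{eq:split}
\sum_{t\text{ good}}a_tD_e(x_t)\le\sum_{\substack{t\text{ good}\\ e\text{ counted in }Y_t}}a_tD_e(x_t)^++\delta A-\sum_{t\text{ good}}a_tD_e(x_t)^-+\sum_{\substack{t\text{ good}\\ t\text{ a miss}}}a_tD_e(x_t)^+ .
\end{equation}
We show that the negative sum cancels the last sum, up to nonnegative errors. We multiply these errors by $\kappa_e$ and add them to $\Err$.

Errors of $O(\delta A)$ per arc total $O(A/Q)\lesssim GA/s$. Misses in the first epoch total $O(L^2Q)$, which is also $\lesssim GA/s$ because $A\ge2^L\ge Q^4$. It remains to treat an epoch $j\ge2$ that contains a good miss.

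\paragraph{Choosing a reference.}
Let $J$ be the set of times in epoch $j-1$ that are good, are not misses, and at which $e$ is not short. No alarm precedes the good miss, so at most $T/8$ times of epoch $j-1$ are not good. The arc is still unknown, so it has been short at most $T/8$ times. Hence $|J|\ge T/2$. Put
\[
\rho=\frac4T\sum_{\tau\in J}r_\tau(e).
\]
By Markov's inequality, at least $T/4$ times $\tau\in J$ have $r_\tau(e)\le\rho$.

This set of times is determined before the references of epoch $j$ are chosen. The probability that it has size at least $T/4$ and contains no reference is at most $(3/4)^L$. A union bound over arcs and epochs gives probability at most $Q^{-3}$. On that event we set $\Err=QA$, which makes the lemma trivial and adds little to $\Ex[\Err]$. Otherwise, fix a reference $\tau\in J$ with $r_\tau(e)\le\rho$.

\paragraph{Bounding a miss.}
Both stars of $e$ at time $\tau$ are guarded, since $e$ is not short at $\tau$. Let $t$ be a good miss in epoch $j$. Neither star has been listed, because $e$ is unknown. So each of them has $Z_t(\sigma)\ge K$ and does not satisfy~\eqref{eq:surprise}. As there has been no alarm,
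\[
|\sigma|\le Z_t(\sigma)+2sn/p\le3sp\,Z_t(\sigma).
\]
Let $\bar V_\sigma=\max_{t\ge\tau}\Ex[V_\sigma\mid\cF_t]$. Conditioning~\eqref{eq:slots} for time $\tau$ on $\cF_t$, and summing over the two stars of $e$,
\begin{equation}\label{eq:miss}
D_e(x_t)\le r_\tau(e)\Bigl(1+\sum_{\sigma\ni e}\Ex[y_\sigma\mid\cF_t]\Bigr)\le7p\rho+\sum_{\sigma\ni e}\frac{3sp\,\bar V_\sigma}{\kappa_\sigma|\sigma|}.
\end{equation}

\paragraph{The first term of~\eqref{eq:miss}.}
Over all misses in epoch $j$, this term contributes at most
\[
L^2\cdot2^j\cdot7p\rho=\eta\sum_{\tau\in J}a_\tau r_\tau(e),\qquad\text{where }\eta=\frac{56L^2}{s^3}\le\frac1{18L}.
\]
If $e$ is far at $\tau\in J$, Claim~\ref{clm:near} gives $\eta\,r_\tau(e)\le D_e(x_\tau)^-+\delta$. The negative sum in~\eqref{eq:split} cancels this up to $\delta$, and different epochs use disjoint sets $J$. If $e$ is near at $\tau\in J$, then $e\in U_\tau$. Over all arcs and epochs, these near terms add at most $\eta\sum_\tau a_\tau m_\tau$ to $\Err$. Its expectation is $\lesssim GA/s^3$ by Lemma~\ref{lem:cost}.

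\paragraph{The second term of~\eqref{eq:miss}.}
Multiply by $\kappa_e<2\kappa_\sigma$ and sum over the arcs of $\sigma$ and their misses in epoch $j$. Each guarded star adds at most $6L^22^jsp\,\bar V_\sigma$ to $\Err$. Every arc lies in two stars of a given reference, so $\Ex\sum_\sigma V_\sigma\le2G$ by~\eqref{eq:gap}. Fact~\ref{fact:ville} then gives $\Ex\sum_\sigma\bar V_\sigma\lesssim G$. Over all references and epochs, the expected total is $\lesssim spG\cdot A/T=GA/s^2$.

After these cancellations the right side of~\eqref{eq:split} has only nonnegative terms. It therefore also bounds the positive part of the left side. Multiplying by $\kappa_e$ and summing proves the lemma.
\end{proof}

\subsection{Calibration}

\begin{proof}[Proof of Lemma~\ref{lem:cal}]
Fix $t$, and write $r=r_t(e)$ and $\varepsilon=1/s$. Let $\cA$ be the record in line~5 just after $m_t$ is measured. Call a slot $\alpha$ of time $t$ \emph{wild} if $\Ex[|\xi_\alpha|\mid\cA]>s$ or $|\Ex[\xi_\alpha\mid\cF_{t+1}]|>s$. We single out three types of arcs:
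\begin{enumerate}
\item[(i)] $D_e(\tx_t)\ge\varepsilon r+\delta$ and $|D_e(\tx_{t+1})-D_e(\tx_t)|\ge\varepsilon r+2\delta$;
\item[(ii)] one of the slots of $e$ is wild;
\item[(iii)] neither slot is wild, and $|g_{t+1}(e)-D_e(x_{t+1})|>2\varepsilon r$.
\end{enumerate}
An arc of none of these types has $D_e(x_t)^+\le g_{t+1}(e)^++3\varepsilon r+4\delta$. By Lemma~\ref{lem:cost}, such arcs contribute $\lesssim GA/s$ in total. Every other arc of $U_t$ contributes at most its mass, by~\eqref{eq:slots}. We bound the mass of each type.

\paragraph{Type (i).}
Here $\varepsilon\le D_e(x_t)/r\le1$, and the martingale $D_e(x_t)/r$ moves by at least $\varepsilon$ in step $t$. Apply Lemma~\ref{lem:jumps} to each fast item, starting at the time when it is sampled. By~\eqref{eq:budget}, the expected number of pairs of a time $t$ and an already sampled item of type~(i) at $t$ is $\lesssim s^2\cdot ns$. By~\eqref{eq:sampling} and $a_t\le A/T$, the expected mass of type~(i), summed with weights $a_t$, is
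\[
\lesssim\mu\Bigl(\frac AT\cdot ns^3+An\Bigr)\lesssim GA/s .
\]

\paragraph{Type (ii).}
Given $\cF_t$, a slot is wild with probability at most $2/s$. By~\eqref{eq:near}, the expected number of sampled items in $S_t$ with a wild slot is $\lesssim n$. By~\eqref{eq:sampling}, the expected mass of type~(ii) at time $t$ is $\lesssim\mu n=G/s$.

\paragraph{Type (iii).}
Condition on $\cA$ with $m_t>0$. Extend the draws of line~5 to a sequence $e_1,\dots,e_M$, and let $\cA_i$ consist of $\cA$ and $e_1,\dots,e_i$. The index $I$ is independent of the input and of this sequence, and $\cF_{t+1}$ consists of $I$ and $\cA_I$.

The set $U_t$ is the intersection of $E$ with a set of possible arcs determined by $\cA$. Let $e$ be in the latter set. Given the input and $\cA_i$, the probability that $e_{i+1}=e$ is $\one_{e\in E}\cdot\kappa_er/m_t$. So given $\cA_i$, learning that $e_{i+1}=e$ has the same effect on the posterior as learning that $e\in E$. Hence, for $e=e_{I+1}$,
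\[
g_{t+1}(e)=D_e\bigl(\Ex[x^*\mid\cA_{I+1}]\bigr),\qquad D_e(x_{t+1})=D_e\bigl(\Ex[x^*\mid\cA_I]\bigr).
\]

Put $X_i(\alpha)=\Ex[\xi_\alpha\mid\cA_i]$. If $e_{I+1}$ has type~(iii), then by~\eqref{eq:slots} one of its slots satisfies
\[
\Ex\bigl[|\xi_\alpha|\bigm|\cA\bigr]\le s,\qquad|X_I(\alpha)|\le s,\qquad|X_{I+1}(\alpha)-X_I(\alpha)|\ge\varepsilon .
\]
For a slot with the first property, apply Lemma~\ref{lem:jumps} to $X_i(\alpha)+2s$ with $B=3s$. In expectation, at most $36s^4$ indices have the other two properties. So $e_{I+1}$ has type~(iii) with probability at most $36s^4nL^3/M\lesssim1/s$.

This probability equals the expected fraction of $m_t$ that has type~(iii). By Lemma~\ref{lem:cost}, the expected mass of type~(iii) at time $t$ is $\lesssim G/s$. Summing types~(ii) and~(iii) with weights $a_t$ completes the proof.
\end{proof}

\section{An Algorithm for Worst-Case Inputs}\label{sec:worst}

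An optimal flow may use $\Omega(n^2)$ arcs, so we output it implicitly, as in~\cite{BSW}. A \emph{description} of a flow $f$ is a string that determines $f_e$ from the tuple $e$, for every $e\in E$.

\begin{theorem}[Formal version of Result~\ref{res:main}]\label{thm:main}
For every integer $1\le p\le n^{1/3}$, there is an algorithm that uses $O(\log nW)$ random bits and $\Ot(p)$ rounds of $\lceil n^2/p^3\rceil$ measurements. On every input, with probability at least $1-1/n$, it either correctly reports infeasibility or outputs an $\Ot(n)$-bit description of an integral minimum-cost flow.
\end{theorem}

We first compute optimal potentials. The step from potentials to flows uses standard perturbations and is proved in Appendix~\ref{app:flow}.

\begin{lemma}\label{lem:dual}
On every feasible input, an integer minimizer of $\Phi$ can be found in $\Ot(p)$ rounds with probability at least $1-1/Q$.
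\end{lemma}

\begin{lemma}\label{lem:flow}
Finding a description of a minimum-cost flow, or detecting infeasibility, reduces with error $O(n^{-2})$ to minimizing $\Phi$ on one feasible input with $n+1$ vertices and weights $(nW)^{O(1)}$. The reduction preserves measurements and uses $\Ot(1)$ further rounds. The description consists of $\Ot(n)$ bits and the random choices of the reduction.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The two lemmas give a distribution over deterministic algorithms with error at most $1/(2n)$ on every input, for large $n$. We reduce the randomness as in~\cite{New}. There are $2^{O(n^2L)}$ inputs. By a Chernoff bound and a union bound, some multiset of $(nL)^{O(1)}$ of these algorithms has error at most $1/n$ on every input. A uniform member is specified by $O(\log nW)$ bits, which we include in the description.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dual}]
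Fix $\Lambda$ and consider the following finite game. One player chooses a feasible input with $\min\Phi\le\Lambda$. The other chooses a deterministic algorithm within the round bound of Theorem~\ref{thm:prior}, and wins if it finds a witness. Fixing the random choices in Theorem~\ref{thm:prior} shows that every distribution on inputs has a response that wins with probability at least $1/2$. By the minimax theorem, one randomized algorithm wins with probability at least $1/2$ on every such input.

Repeat this algorithm $O(L)$ times and test each output. If $\min\Phi\le\Lambda$, we find a witness except with probability $Q^{-2}$. If $\min\Phi>\Lambda$, there is no witness, since $\min\Phi$ is an integer. Binary search over $\Lambda$ thus yields a point $x$ with $\Phi(x)<\min\Phi+1$.

For uniform $\theta\in[0,1)$, put $x^\theta_u=\lfloor x_u+\theta\rfloor$. Then $x^\theta$ has mean $x$, and $x^\theta_u-x^\theta_v$ is always the floor or the ceiling of $x_u-x_v$. Each function $z\mapsto(z-c_e)^+$ is affine between consecutive integers, so $\Ex\,\Phi(x^\theta)=\Phi(x)$. Hence some $x^\theta$ has integer value less than $\min\Phi+1$ and is optimal. There are at most $n+1$ distinct vectors $x^\theta$, and we evaluate them all.
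\end{proof}

\begin{corollary}[Implies Result~\ref{res:models}]
For every integer $1\le p\le n^{1/3}$, minimum-cost flow can be solved with probability at least $1-1/n$ in each of the following ways.
\begin{enumerate}
\item By parties who partition the arcs, in $\Ot(p)$ blackboard rounds with $\Ot(n^2/p^3)$ bits per party and round.
\item In the Congested Clique, in $\Ot(n^{1/3})$ rounds. Here each vertex knows its arcs and its supply, and can send $O(\log n)$ bits to each other vertex per round.
\item In a dynamic stream, in $\Ot(p)$ passes and $\Ot(n^2/p^2)$ space. As in~\cite{AKZ}, space is counted between updates.
\end{enumerate}
\end{corollary}

\begin{proof}
In the first two models, the random bits and the supplies are shared first. On a blackboard, each party writes its contribution to each measurement.

In the Congested Clique, take $p=\lfloor n^{1/3}\rfloor$, so that $k=O(n)$. Assign $O(1)$ measurements of the current round to each vertex. It collects every vertex's contribution from outgoing arcs and sends the totals to all vertices.

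In a stream, each pass maintains $k$ counters, adding $w(e)$ on an insertion and subtracting it on a deletion. We also store the random bits and all earlier answers.
\end{proof}

The blackboard protocol also works when the parties hold segments of a dynamic stream. We leave open whether $n^{1/3}$ rounds are necessary, and whether the same number of passes can be achieved with $\Ot(n)$ memory in total.

\appendix
\section{Basic Tools}\label{app:tools}

\subsection{Martingales}

All martingales in this paper have finitely many steps.

\begin{fact}[Ville's inequality]\label{fact:ville}
A nonnegative martingale satisfies $\Pr[\max_iX_i>\lambda]\le\Ex[X_0]/\lambda$. If it is bounded by $Q$, integrating over $\lambda\in[\delta,Q]$ gives $\Ex[\max_iX_i]\le\delta+\Ex[X_0]\ln(Q/\delta)$.
\end{fact}

\begin{lemma}\label{lem:jumps}
Let $X_0,\dots,X_m$ be a martingale and let $0<\varepsilon\le B$. The expected number of indices $i$ with $\varepsilon\le X_i\le B$ and $|X_{i+1}-X_i|\ge\varepsilon$ is at most $4B\,\Ex[X_m^+]/\varepsilon^2$.
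\end{lemma}

\begin{proof}
Let $\psi$ be the continuously differentiable convex function that is zero on $(-\infty,0]$, equals $z^2/2$ on $[0,2B]$, and is affine afterwards. Then $0\le\psi(z)\le2Bz^+$. The quantity
\[
\psi(X_{i+1})-\psi(X_i)-\psi'(X_i)(X_{i+1}-X_i)
\]
is always nonnegative, and it is at least $\varepsilon^2/2$ at each counted index. Its sum over $i$ has expectation at most $\Ex\,\psi(X_m)$.
\end{proof}

\subsection{Adaptive Sampling}

\begin{lemma}\label{lem:sampling}
Let finitely many items have independent uniform marks in $[0,1]$. A process raises their rates within $[0,1]$ over time, using only independent randomness and the history of which items are sampled. Let $\cS$ be a fixed family of sets of items. Then for every time $t$ and every random $S\in\cS$,
\[
\Ex[\pi_t(S)]\le3\,\Ex[N_t(S)]+3\ln|\cS| .
\]
\end{lemma}

\begin{proof}
We may regard all rates as starting at zero. Give an item of rate $\pi$ the value $1/2$ if it is sampled, and $1+\pi/2$ otherwise. Given the history, the marks of unsampled items are independent and uniform above their rates. If the rate of such an item rises from $\pi$ to $\pi'$, its expected new value is
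\[
\frac{(1-\pi')(1+\pi'/2)+(\pi'-\pi)/2}{1-\pi}=\frac{1-\pi/2-\pi'^2/2}{1-\pi}\le1+\frac\pi2 .
\]
So the product of the values over any fixed set is a supermartingale that starts at $1$. The product over $S$ is at most the sum of these products over $\cS$, and hence has expectation at most $|\cS|$.

Apply Jensen's inequality and the bound $\ln(1+\pi/2)\ge0.4\pi$. This gives
\[
0.4\,\Ex[\pi_t(S)-N_t(S)]-\ln2\cdot\Ex[N_t(S)]\le\ln|\cS| ,
\]
and the lemma follows.
\end{proof}

\subsection{Sparse Covers}

\begin{fact}[\cite{AP}]\label{fact:cover}
Let $L$ be at least a sufficiently large constant times $\log n$. For every pseudometric on $n$ points and every $\rho>0$, there is a family of clusters with three properties. Each cluster has a center within distance $\rho$ of all its points. Any two points at distance at most $\rho/L$ lie in a common cluster. Each point lies in at most $L$ clusters.
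\end{fact}

\section{Missing Proofs in Section~\ref{sec:worst}}\label{app:flow}

\begin{proof}[Proof of Lemma~\ref{lem:flow}]
We modify the input in three steps. Each new arc is either known or a known function of one input arc, so measurements are preserved.

\paragraph{Feasibility.}
Add a vertex $o$ of supply zero, with arcs to and from every vertex, each of capacity $W+1$ and cost $nW$. The new input is feasible. If the original input is feasible, then no optimal flow uses $o$. Otherwise its difference from a flow avoiding $o$ would contain a simple residual cycle through $o$, of cost at most $-2nW+nW<0$. It therefore suffices to solve the new input and inspect the arcs at $o$.

\paragraph{Nondegeneracy.}
Let $P=n+1$. Multiply all capacities by $P$. Give each $u\ne o$ the supply $Pb_u+1$, and give $o$ the supply $-n$. This input is still feasible through $o$. No nonempty proper set of vertices has total supply divisible by $P$. So in every feasible flow, the arcs that lie strictly between their bounds connect all vertices.

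\paragraph{Uniqueness.}
As in the isolation lemma~\cite{MVV}, replace $c_e$ by $c'_e=(nW)^{20}c_e+\zeta_e$, where the $\zeta_e$ are independent and uniform in $[(nW)^{10}]$. As a function of one $\zeta_e$, the optimal cost is concave and piecewise linear, with integer slopes in $[0,P(W+1)]$. It thus has at most $P(W+1)$ breakpoints, and away from them all optimal flows agree on $e$. By a union bound, the optimal flow $f'$ is unique except with probability $O(n^{-2})$.

\paragraph{Recovering the flow.}
Let $x$ be an optimal dual solution of the modified input. Call an arc \emph{tight} if $x_u-x_v=c'_e$. Take a spanning tree of arcs on which $f'$ is strictly between its bounds. These arcs are tight. Any further tight arc would close a cycle of cost zero, along which $f'$ could be changed in at least one direction. By uniqueness, the tight arcs are exactly this tree, and we list them.

Define $f$ for the unscaled capacities and supplies as follows. Outside the tree, put $f_e=\kappa_e$ if $x_u-x_v>c'_e$, and $f_e=0$ otherwise. Measure the net outflow of these arcs at each vertex, and determine $f$ on the tree by flow conservation. Then $f$ is integral, and $|Pf_e-f'_e|\le n<P$ on every tree arc. Hence $0\le f\le\kappa$.

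By complementary slackness with $x$, the flow $f$ is optimal for the costs $c'$. The perturbations $\zeta$ contribute less than $(nW)^{20}$ to the cost of any flow, so $f$ is also optimal for $c$. It is described by $x$, the perturbations, and its values on the tree.
\end{proof}

\end{document}
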